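\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Metrics on open surfaces]{K\"ahler metrics\\ on open complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex surface with a complete pluriclosed metric is
K\"ahlerian on every relatively compact open subset, provided that it is
non-parabolic or has vanishing first Betti number. We deduce that every
non-compact weakly 1-complete surface admits a complete K\"ahler metric.
\end{abstract}

\maketitle

A compact complex surface with even first Betti number is K\"ahlerian; see
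\cite{Buc} and \cite{Lam} for the direct proofs. We shall prove a counterpart
of this result for open surfaces, in which a completeness assumption takes the
place of compactness.

\begin{theorem}\label{main}
Let $X$ be a complex surface with a complete pluriclosed metric $\omega$.
Suppose that $b_1(X)=0$, or that $(X,\omega)$ is non-parabolic. Then every
relatively compact open subset of $X$ is K\"ahlerian.
\end{theorem}

Surfaces are connected, and a Hermitian metric is identified with its
$(1,1)$-form. The metric is {\it pluriclosed} if $dd^c\omega=0$. A function $u$
is {\it subharmonic} if $dd^cu\wedge\omega\ge0$, and $(X,\omega)$ is
{\it non-parabolic} if some non-constant subharmonic function is bounded above.
No curvature bound and no finiteness of the topology are assumed.

Our starting point is a question of Brunella \cite{Bru}. Having constructed
locally conformally K\"ahler metrics on all Kato surfaces, he asked whether the
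universal covering of every compact surface is K\"ahlerian. A positive answer
follows from \cite{Bru}, \cite{Bel} and the classification of surfaces, once
this is completed by the recently announced proof of the global spherical shell
conjecture \cite{OAI}, \cite{Li}. Now, every compact surface has a pluriclosed
metric \cite{Gau}, whose lift is complete. So Theorem \ref{main} shows that, on
relatively compact subsets, the phenomenon depends neither on the classification
nor on the existence of a compact quotient. Completeness is essential: every open
surface has a pluriclosed metric (Lemma \ref{rho}), while some complex structures
on ${\mathbb R}^4$ contain compact curves \cite{DKZ}.

We obtain a global statement for {\it weakly 1-complete} surfaces, that is, those
with a smooth plurisubharmonic exhaustion. This class includes compact surfaces,
Stein surfaces, proper fibrations over open curves, and many surfaces without
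non-constant holomorphic functions; see \cite{Ohs} and \cite{MST}. Let us call
{\it positive cycle} a non-zero closed positive $(1,1)$-current with compact
support.

\begin{theorem}\label{weak}
Every non-compact weakly 1-complete surface admits a complete K\"ahler metric.
Moreover, for a closed real $(1,1)$-form $\eta$ on such a surface, there is a
smooth function $\psi$ with $\eta+dd^c\psi>0$ if and only if $\eta$ is positive
on every positive cycle.
\end{theorem}

\begin{corollary}\label{cor}
A weakly 1-complete surface is K\"ahlerian unless it is compact with odd first
Betti number. If it is not compact, each of its relatively compact open subsets
has an injective holomorphic immersion into ${\mathbb P}^5$.
\end{corollary}

To our knowledge these statements are new even for a real analytic exhaustion.
Both theorems use the following criterion, which for compact surfaces goes back
to \cite{HL} and \cite{Lam}.

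\begin{theorem}\label{crit}
A compact subset $K$ of a complex surface $X$ has a K\"ahlerian neighbourhood if
and only if some closed real $2$-form, defined near $K$, is positive on every
positive cycle supported in $K$. All the relatively compact open subsets of $X$
are K\"ahlerian if and only if no positive cycle is homologous to zero in $X$.
\end{theorem}

The proof of Theorem \ref{crit} adapts the arguments of Buchdahl and Lamari. The
main work is to exclude positive cycles homologous to zero, which is done through
Proposition \ref{key}. There we produce an $L^2$ holomorphic $1$-form and study
its foliation, an idea taken from Gromov \cite{Gro} and Napier--Ramachandran
\cite{NR}. Their arguments need a K\"ahler metric, together with bounded geometry
or an exhaustion, and lead to a proper fibration. None of this is available here.
We use instead a bounded real analytic potential for the transverse area form of
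the foliation.

\subsection*{Hermitian metrics on open surfaces}

We put $d^c=i(\db-\partial)$, so that $dd^c=2i\partial\db$. Given a metric
$\omega$, define $\tr\gamma$ by $\gamma\wedge\omega=(\tr\gamma)\,\omega^2$, and
set $\Delta=\tr dd^c$. This is an elliptic operator without constant term, so the
strong maximum principle holds for it. Plurisubharmonic (psh) functions are
subharmonic. A $(1,1)$-form $\pi$ is {\it primitive} if $\tr\pi=0$; it is then
anti-self-dual, and $\pi\wedge\bar\pi=-|\pi|^2\,{\rm vol}$. Test functions and
forms are smooth and compactly supported, and $C$ denotes various positive
constants.

If $X$ is not compact, we fix an exhaustion by smoothly bounded domains
$X_j\Subset X$. We denote by $G_jg$ the solution of $\Delta u=g$ on $X_j$ with
$u=0$ on $\partial X_j$.

\begin{lemma}\label{rho}
Let $X$ be non-compact. Let $\mathcal E$ be a vector space of real test functions
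which contains $\Delta\psi$ for every real test function $\psi$, and contains no
non-negative function other than $0$. Then there is a smooth function $\rho>0$
such that $\int g\rho\,\omega^2=0$ for all $g\in\mathcal E$. In particular
$\rho\omega$ is pluriclosed.
\end{lemma}

\begin{proof}
Fix a test function $g_0\ge0$, $g_0\ne0$. For a real test function $g$ set
$$q(g)=\inf\{c\in{\mathbb R} : g+e\le cg_0\ \text{for some }e\in\mathcal E\}.$$
We check that $q(g)<\infty$. Let $X_j$ contain the supports of $g$ and $g_0$. For
large $c$ the function $u=G_j(g-cg_0)$ is positive on these supports, hence on
$X_j$. Take a convex function $\lambda$ vanishing near $0$, with $\lambda'=1$ at
the values taken by $u$ on the two supports. Then $\lambda(u)$ is a test function
and $g-\Delta\lambda(u)\le cg_0$.

By the hypothesis on $\mathcal E$ we have $q(0)=0$ and $q(g_0)=1$. So $q$ is
finite and sublinear, and there is a linear form $\mu\le q$ with $\mu(g_0)=1$. It
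is a positive measure which annihilates $\mathcal E$. It solves the adjoint
equation $\Delta^*\mu=0$, so it has a smooth and strictly positive density.
\end{proof}

By the maximum principle, the space of all $\Delta\psi$ satisfies the hypothesis.
Thus every metric on an open surface is conformal to a pluriclosed one.

We shall use two further tools. The first is a form of the Hahn--Banach theorem.
Let $P$ be a convex cone in a real vector space, $A$ a linear map to a normed
space, and $\ell$ a linear form.
\begin{enumerate}
\item[(HB)] If $\ell(x)\le C\|Ax\|$ on $P$, there is a continuous linear form
$\Lambda$ with $\ell(x)\le\Lambda(Ax)$ on $P$.
\end{enumerate}
Indeed, any linear form below $e\mapsto\inf_{x\in P}(C\|e+Ax\|-\ell(x))$ will do.
The second is Demailly's regularization \cite[Prop.~3.7]{Dem},
\cite[Thm.~3.2]{DP}.
\begin{enumerate}
\item[(Reg)] Let $\eta$ be a smooth closed real $(1,1)$-form and $\psi$ a
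quasi-psh function with $\eta+dd^c\psi\ge\omega$ on $U$. Let $U'\Subset U$. Then
there is a function $\psi_1$ on $U'$ with $\eta+dd^c\psi_1\ge\omega/2$, which is
smooth outside a nowhere dense analytic set $Z$ and has logarithmic poles along
$Z$. Its Lelong numbers do not exceed those of $\psi$.
\end{enumerate}
This is usually stated for $U'=U$ compact. The proof glues finitely many local
Bergman approximations, and applies as it stands to $U'\Subset U$.

\subsection*{From taming forms to K\"ahler forms}

We prove Theorem \ref{crit}. Both conditions are clearly necessary. Say that a
real $2$-form {\it tames} $K$ if its $(1,1)$-part is positive definite at each
point of $K$. Such forms make up an open convex cone among the continuous
$2$-forms along $K$. A non-zero continuous linear form which is non-negative on
this cone is a positive $(1,1)$-current supported in $K$. Separating the cone
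from an affine subspace, as in \cite{Sul}, we obtain two facts.
\begin{enumerate}
\item[(i)] If a closed form $\Omega_0$ is positive on all positive cycles
supported in $K$, then $\Omega_0+d\tau$ tames $K$ for some $1$-form $\tau$.
\item[(ii)] If no positive cycle supported in $K$ is homologous to zero in $X$,
then some closed form on $X$ tames $K$.
\end{enumerate}
It remains to show that $K$ has a K\"ahlerian neighbourhood when a closed form
$\Omega$ tames it.

Choose $K\subset U'\Subset U$, with $\overline U$ compact and
$\omega=\Omega^{1,1}>0$ on $\overline U$. Let $R\ge0$ be a test $(1,1)$-form and
$S$ a real test $1$-form on $U$. Put
$$e=R-(dS)^{1,1},\qquad\beta=(dS)^{2,0},\qquad m=\int R\wedge\omega,\qquad
\varepsilon=\sup|e|.$$
We have $R\wedge R\ge0$ and
$$0=\int dS\wedge dS=\int(R-e)^2+2\int\beta\wedge\bar\beta,$$
so $\|\beta\|_{L^2}^2\le C(\varepsilon m+\varepsilon^2)$. From
$\int dS\wedge\Omega=0$ we get $m\le C(\varepsilon+\|\beta\|_{L^2})$. Together
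these give $m\le C\varepsilon$. By (HB) there is a $(1,1)$-current $T$ on $U$
such that $T(R-(dS)^{1,1})\ge\int R\wedge\omega$ for all $R$ and $S$. In other
words, $T$ is closed and $T\ge\omega$.

Remove from $T$ the divisorial part of its Siu decomposition \cite{Siu}. This
part is singular with respect to Lebesgue measure, so we still have $T\ge\omega$,
and the generic Lelong number along every curve is now zero. Write
$T=\eta+dd^c\psi$ with $\eta$ smooth, and apply (Reg). The set $Z$ contains no
curve, so it is discrete. Near each point of $Z$, the current $\eta+dd^c\psi_1$
has a strictly psh potential with an isolated pole. As in \cite{Miy}, we replace
this potential by its regularized maximum with $\|z\|^2-N$, for $N$ large. The
result is a K\"ahler form on $U'$. \qed

\subsection*{Green potentials}

From here until the proof of Theorem \ref{main} is completed, $X$ is not compact
and $\omega$ is complete and pluriclosed. Completeness gives test functions
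$0\le\chi_k\le1$, equal to $1$ on any given compact set for $k$ large, with
$\sup|d\chi_k|\to0$. If $u$ is real and vanishes on $\partial X_j$, then
$\int_{X_j}dd^c(u^2)\wedge\omega=0$, because $\omega$ is pluriclosed. That is,
\begin{equation}\label{energy}
\int_{X_j}du\wedge d^cu\wedge\omega=-\int_{X_j}u\,\Delta u\;\omega^2 .
\end{equation}

\begin{lemma}\label{stokes}
Let $\pi$ be a smooth closed primitive $(1,1)$-form. Suppose that
$\pi=\db b+\gamma$, where $b$ is a smooth $L^2$ form of type $(1,0)$, and $\gamma$
is a test form with $\int\gamma\wedge\bar\pi=0$. Then $\pi=0$.
\end{lemma}

\begin{proof}
For large $k$, Stokes' theorem gives
$$\|\chi_k\pi\|_{L^2}^2=\Big|\int\db(\chi_k^2)\wedge b\wedge\bar\pi\Big|
\le C\sup|d\chi_k|\,\|b\|_{L^2}\,\|\chi_k\pi\|_{L^2}.\qedhere$$
\end{proof}

\begin{lemma}\label{basic}
Let $\alpha$ be a closed holomorphic $L^2$ $1$-form, and
$\Theta=i\alpha\wedge\bar\alpha$. Let $\kappa\ge0$ be a bounded smooth function
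with $d\kappa\wedge\Theta=0$. If $s$ is smooth, bounded and psh near the support
of $\kappa$, then $\partial s\wedge\alpha=0$ on $\{\kappa>0\}$.
\end{lemma}

\begin{proof}
We may assume $s\ge0$. Put $I_k=\int\chi_k^2\kappa\,ds\wedge d^cs\wedge\Theta$.
Stokes' theorem and the Cauchy--Schwarz inequality give
$$I_k\le-2\int\chi_k\kappa s\,d\chi_k\wedge d^cs\wedge\Theta
\le C\,I_k^{1/2}\sup|d\chi_k|\,\|\alpha\|_{L^2}.\qedhere$$
\end{proof}

\begin{lemma}\label{green}
Suppose that $X$ is non-parabolic.
\begin{enumerate}
\item[(a)] For every test function $g$, the functions $G_jg$ converge to a bounded
solution $Gg$ of $\Delta u=g$ whose differential is in $L^2$. For every negative
subharmonic function $s$ one has $|Gg|\le C|s|$.
\end{enumerate}
Let $f=Gg$, where $g\ge0$ and $g\ne0$. Then $f<0$, $\sup f=0$, and:
\begin{enumerate}
\item[(b)] If $s$ is subharmonic on $X$ and $s\le C|f|$, then $s\le0$. This
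applies in particular if $s$ is bounded above, and $s\le0$ wherever $|f|$ is
small enough.
\item[(c)] Let $\varepsilon>0$. If $s$ is psh on $\{f>-\varepsilon\}$, the value
$-\infty$ being allowed identically, and $e^s\le C|f|$, then $s\equiv-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $g\ge0$, $g\neq0$. The functions $u_j=G_jg$ are negative and
decrease with $j$, and $M_j=\sup|u_j|$ is attained on the support $L$ of $g$. If
$M_j\to\infty$, a subsequence of $u_j/M_j$ converges to a harmonic function which
attains its minimum $-1$, hence to $-1$. Take a non-constant subharmonic $s$ with
$\sup s=0$, and put $\delta=-\max_Ls>0$. The maximum principle on $X_j\setminus L$
gives $s\le\delta u_j/M_j$. So $s\le-\delta$, a contradiction.

Thus the $u_j$ are uniformly bounded and converge, and (\ref{energy}) bounds their
energies. For any negative subharmonic $s$, the inequality $u_j\ge Cs$ holds on
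$L$ with $C$ independent of $j$, and so it holds on $X_j$.

(b) The function $s+C(f-G_jg)$ is subharmonic on $X_j$ and non-positive on
$\partial X_j$. Let $j\to\infty$. Taking for $s$ a positive constant shows that
$\sup f=0$.

(c) We may assume $s\le-1$. For $N>0$, the function $(s+N(f+\varepsilon))^+$
extends by zero to a bounded subharmonic function on $X$. It vanishes where $|f|$
is small, so it is zero by (b). Let $N\to\infty$.
\end{proof}

\subsection*{A holomorphic form and its potential}

The following statement is the core of the paper.

\begin{proposition}\label{key}
Let $X$ be non-compact and satisfy the hypotheses of Theorem \ref{main}. Let
$\sigma$ be a real test $1$-form such that $d\sigma$ is of type $(1,1)$ and
$\tr d\sigma\ge0$. Then $\tr d\sigma=0$.
\end{proposition}

We argue by contradiction, and suppose that $\tr d\sigma\not\equiv0$. Write
$\sigma=a+\bar a$ with $a$ of type $(0,1)$, so that $\db a=0$. Fix a compact set
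$K$ containing the support of $\sigma$ in its interior. In this subsection and the
next two, $X$ is non-parabolic.

Put $w=G(2i\tr\partial a)$. The form $\partial(a-\db w)$ is closed and primitive.
Lemma \ref{stokes}, applied to its conjugate with $\gamma=0$, shows that it
vanishes. Therefore
\begin{equation}\label{dec}
a=\db w+\bar\alpha,
\end{equation}
where $\alpha$ is a closed holomorphic $1$-form in $L^2$. Write $w=v+if$. Then
$d\sigma=dd^cf$ and $f=G(\tr d\sigma)$, so Lemma \ref{green} applies to this $f$.
In particular $f<0$ and $|w|\le C|f|$. Outside $K$, the functions $v$ and $f$ are
pluriharmonic, and
\begin{equation}\label{out}
\db w=-\bar\alpha,\qquad dv+d^cf=-2\re\alpha .
\end{equation}

Fix $\varepsilon>0$ so small that the non-empty open set $V=\{f>-\varepsilon\}$ is
disjoint from $K$. If $\alpha=0$, then $w$ is holomorphic on $V$. Lemma
\ref{green}(c), applied to $\log|w|$, gives $w=0$ on $V$, which contradicts $f<0$.
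Hence $\alpha\ne0$. Put $\Theta=i\alpha\wedge\bar\alpha$.

\begin{lemma}\label{pot}
There is a smooth function $\Phi<0$ on $X$ such that
$$dd^c\Phi=2\Theta,\qquad\partial\Phi\wedge\alpha=0,\qquad
C^{-1}|f|\le|\Phi|\le C|f|.$$
\end{lemma}

\begin{proof}
By (\ref{out}), $dd^c|w|^2\ge2\Theta$ outside $K$. Choose a test function
$g_1\ge0$ so large that $s=|w|^2+Gg_1$ satisfies $\Delta s\ge2\tr\Theta$ and
$s\le0$ on $X$. This is possible because $|w|^2\le C|f|$, and $|f|\le C|Gg_1|$ for
any non-zero $g_1\ge0$. The functions $G_j(2\tr\Theta)$ lie between $s$ and $0$, so
they decrease to a negative solution $\Phi$ of $\Delta\Phi=2\tr\Theta$. We have
$|\Phi|\le|Gg_1|\le C|f|$, and $|f|\le C|\Phi|$ by Lemma \ref{green}(a). Since
$\int\Theta\wedge\omega<\infty$, identity (\ref{energy}) gives $d\Phi\in L^2$.

The form $\pi=2\Theta-dd^c\Phi$ is real, closed and primitive. By (\ref{dec}),
$$\pi=\db\,(2iw\alpha+2i\partial\Phi)+\gamma,\qquad\gamma=-2i\,a\wedge\alpha .$$
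Here $\gamma\wedge\Theta=0$, and $\int\gamma\wedge dd^c\Phi=0$ because $\gamma$ is
a $\db$-closed test form. So $\pi=0$ by Lemma \ref{stokes}. Finally $\Phi$ is
bounded and psh, and Lemma \ref{basic} with $\kappa=1$ gives
$\partial\Phi\wedge\alpha=0$.
\end{proof}

If $z$ is a local primitive of $\alpha$, we can write
\begin{equation}\label{loc}
\Phi=|z|^2+\re h,\qquad h\ \text{holomorphic},\qquad dh\wedge dz=0 .
\end{equation}
In particular $\Phi$ is real analytic. Call {\it first integral} a non-constant
meromorphic function $F$ on $X$ with $dF\wedge\alpha=0$. We distinguish two cases.

\subsection*{The case without first integrals}

Define local meromorphic functions by $dh=h_1\,dz$ and $dh_1=h_2\,dz$. Where
$\alpha\ne0$ we have $h_2=2\,\partial^2\Phi/\partial z^2$. So $h_2$ does not depend
on the choices, and is a global meromorphic function with $dh_2\wedge\alpha=0$. It
must be constant. Consequently, on the universal covering $\Phi=P(z)$, where $P$
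is a real polynomial of degree two in $\re z$ and $\im z$.

The form $\alpha$ is not exact, since a primitive would be a first integral. The
polynomial $P$ is invariant under translation by any period of $\alpha$, hence
under translation by its real multiples. Thus $P$ depends on only one real affine
coordinate $y$, and $y$ is invariant under all the periods. Since $P$ is strictly
subharmonic and takes negative values, we may normalize $y$ so that
$$\Phi=c_0(y^2-1),\quad c_0>0,\qquad\alpha=c\,\partial y,\quad c\in{\mathbb C}^*.$$
Here $y$ is a pluriharmonic function on $X$, and $|y|<1$.

By (\ref{out}), $q=w+\bar cy$ is holomorphic on $V$, and
$$|q^2-\bar c^{\,2}|\le C(|w|+|\Phi|)\le C|f| .$$
Lemma \ref{green}(c) gives $q^2=\bar c^{\,2}$ on $V$. Hence
$f=(\im\bar c)(\pm1-y)$ on each component of $V$. As $f<0$ and $|y|<1$, the sign is
the same on all components. After changing $y$ into $-y$ if necessary, we get
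$1-y\le C|f|$ on $V$, and therefore on $X$. Lemma \ref{green}(b) now gives
$1-y\le0$, which is absurd.

\subsection*{The case with a first integral}

Let $F$ be a first integral. It has no indeterminacy point. Indeed, infinitely
many level curves of $F$ would pass through such a point, and the local function
$z$ would take one and the same value on all of them. So $F$ is a holomorphic map
to ${\mathbb P}^1$.

We first construct a Riemann surface. Near any $x\in X$ the map $(F,z,h)$ has rank
one, so it factors through the normalization of an irreducible germ of curve. In
this way $\alpha$ and $\Phi$ are expressed by convergent Puiseux expansions in the
variable $F$, centred at $F(x)$. Let $p(x)$ be this pair of expansions, taken with
minimal ramification, and let $B$ be the set of all the $p(x)$. We give $B$ the
usual charts of the Riemann surface of a multivalued analytic function, branch
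points included. It is Hausdorff by the identity theorem. We obtain a holomorphic
surjection $p:X\to B$, which is open, with
$$\alpha=p^*\alpha_B,\qquad\Phi=\Phi_B\circ p,\qquad
dd^c\Phi_B=2i\,\alpha_B\wedge\bar\alpha_B .$$
We do not claim that $p$ is proper, or that its fibres are connected. Put
$B^\circ=B\setminus p(K)$. Since $|f|$ and $|\Phi|$ are comparable, we may decrease
$\varepsilon$ so that $p(V)\subset B^\circ$.

\begin{lemma}\label{desc}
Over each component of $B^\circ$ on which $\sup\Phi_B=0$, the function $w$ is the
pull-back of a function $w_B=v_B+if_B$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{basic} to $v$ and to $f$, taking for $\kappa$ the pull-back of a
test function on $B^\circ$. It shows that $w$ is locally constant along the regular
part of the fibres over $B^\circ$. Thus, near a point $x\in p^{-1}(B^\circ)$ where
$p$ is a submersion, $w=w_x\circ p$ for a function $w_x$ on a disc
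$D_x\Subset B^\circ$. By (\ref{out}), the difference $w-w_x\circ p$ is holomorphic
on the whole of $p^{-1}(D_x)$. Let $s_x$ be the upper semicontinuous regularization
of
$$b\longmapsto\sup_{p^{-1}(b)}\log|w-w_x\circ p|,\qquad b\in D_x .$$
We have $e^{s_x}\le C|\Phi_B|$, with $C$ independent of $x$.

The function $s_x$ is subharmonic or identically $-\infty$. To see this, let
$D'\Subset D_x$ be a disc. Let $H$ be continuous on $\overline{D'}$, harmonic in
$D'$, and larger than $s_x$ on $\partial D'$. The function
$$\big(\log|w-w_x\circ p|-H\circ p\big)^+\quad\text{on }p^{-1}(D')$$
extends by zero to a bounded psh function on $X$, which vanishes where $|f|$ is
small. It is zero by Lemma \ref{green}(b), and so $s_x\le H$ on $D'$.

For $x'$ close to $x$, the functions $w_{x'}$ and $w_x$ have the same germ at
$p(x')$. Hence $s(x)=s_x(p(x))$ is psh on $p^{-1}(B^\circ)$ outside the critical
set of $p$. It satisfies $e^s\le C|f|$, so it extends across that set. By Lemma
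\ref{green}(c), $s=-\infty$ on $V$.

Let $B'$ be the open set of points of $B^\circ$ near which $w$ descends. If
$s=-\infty$ on an open set $U$, then $w$ is constant on the fibres over a dense
subset of $p(U)$. By continuity and the openness of $p$, we get $p(U)\subset B'$.
In particular $p(V)\subset B'$. Conversely, $s=-\infty$ over $B'$. If a connected
open set $U\subset p^{-1}(B^\circ)$ has an image which meets $B'$, it follows that
$s=-\infty$ on all of $U$. So $B'$ is also closed in $B^\circ$. Every component on
which $\sup\Phi_B=0$ meets $p(V)$, and the lemma follows.
\end{proof}

The surface $B$ is not compact, because of $\Phi_B$. Choose a smoothly bounded
compact domain $D\subset B$ which contains $p(K)$ in its interior. By Stokes'
theorem,
\begin{equation}\label{zero}
\int_{\partial D}\re\alpha_B=0 .
\end{equation}
Let $E$ be one of the finitely many components of $B\setminus D$. We orient
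$\partial E$ as a part of $\partial D$, and compute its contribution to
(\ref{zero}). Exhaust $B$ by smoothly bounded domains $B_j\supset D$. Let $\nu_j$
be the harmonic function on $E\cap B_j$ which equals $1$ on $\partial E$ and $0$ on
the rest of the boundary. These functions increase to a harmonic function
$\nu\le1$. Pulling back to $X$ and using Lemma \ref{green}(b), we have the
following principle.
\begin{enumerate}
\item[($*$)] A subharmonic function on $E$ which tends to $0$ on $\partial E$ and
is at most $C|\Phi_B|$ is non-positive.
\end{enumerate}

Suppose first that $\sup_E\Phi_B<0$. Applying ($*$) to $1-\nu$ gives $\nu=1$. So
the flux $\int_{\partial E}d^c\nu_j$ tends to $0$, and with it the Dirichlet
integral of $\nu_j$. Since $\Phi_B$ is bounded, Green's formula shows that
$\int_{E\cap B_j}\nu_j\,dd^c\Phi_B$ is bounded. Hence $\alpha_B$ is square
integrable on $E$, and
$$\Big|\int_{\partial E}\alpha_B\Big|=\Big|\int_{E\cap B_j}d\nu_j\wedge\alpha_B\Big|
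\longrightarrow0 .$$
The contribution of $E$ is zero.

Suppose now that $\sup_E\Phi_B=0$, which happens for at least one $E$. The maximum
principle gives $\nu\le C|\Phi_B|$, so $\nu$ is not constant. By Hopf's lemma,
$d^c\nu<0$ along $\partial E$. By Lemma \ref{desc}, $f_B$ is a negative harmonic
function near $\overline E$. Let $u_j$ be harmonic on $E\cap B_j$, equal to $f_B$
on $\partial E$ and to $0$ on the rest of the boundary. Then $f_B\le u_j\le0$, and
($*$) applied to $\lim u_j-f_B$ shows that $u_j\to f_B$. Green's formula gives
$\int_{\partial E}d^cu_j=\int_{\partial E}f_B\,d^c\nu_j$. Passing to the limit and
using (\ref{out}), we find
$$2\int_{\partial E}\re\alpha_B=-\int_{\partial E}d^cf_B
=-\int_{\partial E}f_B\,d^c\nu<0 .$$
This contradicts (\ref{zero}), and proves Proposition \ref{key} for non-parabolic
$X$.

\subsection*{The parabolic case}

Assume now that $X$ is parabolic and $b_1(X)=0$. Fix $x_0\in K$ and put
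$w_j=G_j(2i\tr\partial a)$. Choose complex numbers $\lambda_j$ of modulus one so
that $u_j=\im(\lambda_jw_j)$ vanishes at $x_0$. The $u_j$ are uniformly bounded.
Otherwise a subsequence of $u_j/\sup|u_j|$ would converge to a harmonic function
which vanishes at $x_0$ and whose modulus attains its maximum $1$ on $K$.

Passing to a subsequence, $\lambda_j\to\lambda$ and $u_j\to u$. The function $u$ is
bounded, and $du\in L^2$ by (\ref{energy}). Put $\sigma'=2\re(\lambda a)$. The form
$$d(\sigma'-d^cu)=\db(\bar\lambda\bar a+2i\partial u)+\lambda\,da$$
is closed and primitive, so it vanishes by Lemma \ref{stokes}. As $b_1(X)=0$, we
have $\sigma'-d^cu=dv$ for a real function $v$. Equivalently, $\lambda a=\db q$
with $q=v+iu$.

The function $q$ is holomorphic outside the support of $\sigma$. For small
$\delta>0$, the two functions $H_\pm=e^{\pm\delta v}\cos(\delta u)$ are positive on
$X$ and pluriharmonic outside that support. Let $m_\pm=\min_KH_\pm>0$. Then
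$\max(-H_\pm,-m_\pm)$ is subharmonic on $X$ and negative, hence constant. So
$H_\pm\ge m_\pm$ everywhere, and $v$ is bounded. But
$d\sigma=dd^c\im(\bar\lambda q)$, so $\im(\bar\lambda q)$ is a bounded non-constant
subharmonic function. This contradiction ends the proof of Proposition \ref{key}.
\qed

\subsection*{Conformal rescaling}

We can now prove Theorem \ref{main}. The compact case is contained in \cite{Buc}
and \cite{Lam}, so let $X$ be non-compact. Let $\mathcal E$ be the space of the
functions $\tr d\sigma$, where $\sigma$ is a real test $1$-form with $d\sigma$ of
type $(1,1)$. By Proposition \ref{key} and Lemma \ref{rho}, there is $\rho>0$ such
that $\rho\omega$ is pluriclosed and
$$\int d\sigma\wedge\rho\omega=0\quad\text{for all such }\sigma .$$
This says that $\gamma\mapsto\int\gamma\wedge\rho\omega$, on closed real test
$(1,1)$-forms, depends only on the class of $\gamma$ in $H^2_c(X,{\mathbb R})$. By
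Poincar\'e duality, there is a closed real $2$-form $\Omega_0$ on $X$ with
$\int\gamma\wedge\Omega_0=\int\gamma\wedge\rho\omega$ for all these $\gamma$.

Let $R$ be a positive cycle. Glueing local potentials by a partition of unity, with
the potential $0$ outside the support, we can write $R=\gamma+dd^c\psi$. Here
$\gamma$ is a closed test $(1,1)$-form and $\psi$ has compact support. Therefore
\begin{equation}\label{area}
\int R\wedge\Omega_0=\int R\wedge\rho\omega>0 ,
\end{equation}
and Theorem \ref{crit} concludes the proof. \qed

\subsection*{Weakly 1-complete surfaces}

We turn to Theorem \ref{weak}. Let $X$ be non-compact, with a smooth psh exhaustion
$\varphi\ge0$, and fix a pluriclosed metric $\omega$ on $X$. Given a compact set
$K$, let $Y$ be a component of a sublevel set $\{\varphi<c\}$ which contains it.
Take a convex increasing function $\lambda$ on $(-\infty,c)$, vanishing near
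$\varphi(K)$, with $\lambda''(t)=(c-t)^{-2}$ near $c$. Then
$\omega+dd^c\lambda(\varphi)$ is a complete pluriclosed metric on $Y$, equal to
$\omega$ on $K$. It is non-parabolic, since $\varphi$ is bounded and non-constant
on $Y$.

As $K$ is arbitrary, the conclusion of Proposition \ref{key} holds for
$(X,\omega)$. The argument leading to (\ref{area}) used nothing else, so some closed
form $\Omega_0$ is positive on all positive cycles of $X$. On an open surface
$H^2(X,{\mathcal O})=0$ \cite{Mal}. Writing $\Omega_0^{0,2}=\db b$ and subtracting
$d(b+\bar b)$, we may take $\Omega_0$ of type $(1,1)$.

It is therefore enough to consider a closed real $(1,1)$-form $\eta$ which is
positive on all positive cycles, and to find $\psi$ such that $\eta+dd^c\psi$ is a
complete K\"ahler form. The converse implication in Theorem \ref{weak} is clear. We
proceed in three steps. In the first two, $K$ is any compact set, and
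$K\subset U'\Subset U\Subset Y$, where $Y$ is a component of $\{\varphi<c\}$ for a
regular value $c$.

\smallskip
{\it A K\"ahler current on $U$.} By (i), there are a test $1$-form $\tau$ on $Y$
and $\delta>0$ such that $(\eta+d\tau)^{1,1}\ge2\delta\omega$ on $\overline U$. Let
$R\ge0$ be a test $(1,1)$-form on $U$, and $m=\int R\wedge\omega$. Solve
$\Delta u=\tr R$ on $Y$ with $u=0$ on $\partial Y$. By duality with the adjoint
Dirichlet problem, $\|u\|_{L^1}\le Cm$. Writing $u=u_0(\varphi-c)$, we have
$$\int_Y(dd^cu)^2=\int_{\partial Y}u_0^2\;d^c\varphi\wedge dd^c\varphi\ge0 .$$
The form $\pi=R-dd^cu$ is primitive and $R^2\ge0$, so
$$\|\pi\|^2_{L^2}=-\int_Y\pi^2\le2\int u\,dd^cR\le Cm\sup|dd^cR| .$$
Since $\int R\wedge d\tau=\int\pi\wedge d\tau$, it follows that
$$\int R\wedge\eta\ \ge\ 2\delta m-C\|\pi\|_{L^2}\ \ge\ \delta m-C\sup|dd^cR| .$$
By (HB) there is a distribution $\psi$ on $U$ with $\eta+dd^c\psi\ge\delta\omega$.
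It is then a quasi-psh function.

\smallskip
{\it A K\"ahler form near $K$.} Let $\psi_1$ and $Z$ be given by (Reg) on $U'$. We
remove the poles as in \cite[\S3]{DP}. It suffices to find a smooth $\psi_2$ with
$\eta+dd^c\psi_2>0$ at the points of $Z\cap K$. Indeed, for large $N$, the
regularized maximum of $\psi_1$ and $\psi_2-N$ is then a smooth function which
makes $\eta$ positive on $K$.

Let $\Sigma$ be the finite set of points of $Z\cap K$ at which $Z$ is not a smooth
curve. Adding a $dd^c$-exact form, we may assume that $\eta>0$ near $\Sigma$. On
the normalization of the curves of $Z$ there is a smooth function $h$ with
$\eta+dd^ch>0$. On an open component this is always so, and on a compact one it is
so because $\eta$ has positive integral. Add to $h$ small cut-off logarithmic poles
at the points over $\Sigma$, and take the regularized maximum with a very negative
constant. The new $h$ equals this constant near those points, and $\eta+dd^ch>0$ at
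all the other points over $K$.

Extend $h$ to a smooth function on $U'$, constant near $\Sigma$. Then add a large
multiple of $\sum\theta_i|\zeta_i|^2$, where the $\zeta_i$ are local reduced
equations of the curves of $Z$ and the $\theta_i$ form a partition of unity near
$Z\cap K$. This gives $\psi_2$.

\smallskip
{\it Glueing.} We now have, for each integer $k\ge1$, a smooth function $\psi_k$ on
$X$ with $\eta+dd^c\psi_k>0$ on $\{\varphi\le k\}$. Starting from $\Psi_1=\psi_1$,
we construct functions $\Psi_k$ with the same property. For $N$ large, the function
$$\psi_{k+1}+N\big(\varphi-k+\tfrac12\big)$$
is smaller than $\Psi_k-1$ on $\{\varphi\le k-1\}$, and larger than $\Psi_k+1$ on
$\{\varphi=k\}$. Let $\Psi_{k+1}$ be equal to this function on $\{\varphi\ge k\}$,
and to its regularized maximum with $\Psi_k$ on $\{\varphi\le k\}$. The sequence
$\Psi_k$ is stationary on compact sets, and its limit $\Psi$ satisfies
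$\eta+dd^c\Psi>0$ on $X$. The K\"ahler form $\eta+dd^c(\Psi+\varphi^2)$ dominates
$2\,d\varphi\wedge d^c\varphi$, so it is complete. \qed

\smallskip
The first assertion of Corollary \ref{cor} follows from Theorem \ref{weak} and the
compact case. For the second, take components $Y'\Subset Y$ of two regular sublevel
sets, both containing the given open set. The space $H^2(Y,{\mathbb R})$ is finite
dimensional. Perturbing and rescaling a K\"ahler form, we get a closed form on $Y$
with integral class which tames $\overline{Y'}$. As $H^2(Y,{\mathcal O})=0$, this is
the Chern class of a holomorphic line bundle. By Theorem \ref{weak}, the bundle is
positive on the weakly 1-complete surface $Y'$. Finally, a weakly 1-complete
$n$-fold with a positive line bundle has an injective holomorphic immersion into
${\mathbb P}^{2n+1}$ \cite{Tak}. \qed

\subsection*{Remark}

Theorem \ref{main} applies to every relatively compact domain with non-empty smooth
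pseudoconvex boundary in a complex surface, although such a domain need not be
weakly 1-complete \cite{DF}. Let $\omega$ be pluriclosed near the closure, let
$\delta>0$ be a small defining function, and put $s=-\log\delta$. Pseudoconvexity
gives $dd^cs\ge\frac12\,ds\wedge d^cs-C\omega$. Hence, for a large constant $N$,
$$\omega'=N\omega+dd^c\log s\ \ge\ \omega+\frac1{4s}\,ds\wedge d^cs$$
is complete and pluriclosed. Near the boundary we have
$dd^c(-1/s)\ge s^{-2}(\frac14\,ds\wedge d^cs-C\omega)$. With respect to $\omega'$,
the trace of $\omega$ is bounded, while that of $ds\wedge d^cs$ is at least $s/C$,
as one sees by evaluating on a normal vector. So $\max(-1/s,-\varepsilon)$ is
subharmonic for small $\varepsilon$, and $\omega'$ is non-parabolic.

\subsection*{Remark}

By Theorem \ref{crit}, a smooth compact Levi-flat hypersurface in a complex surface
has a K\"ahlerian neighbourhood if and only if its Levi foliation is taut, that is,
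if and only if some closed $2$-form on the hypersurface is positive on the leaves.
Indeed, extend such a form by a retraction and add a large multiple of
$d(r\,d^cr)$, where $r$ is a defining function. The result tames the hypersurface.

\subsection*{Remark}

Under the hypotheses of Theorem \ref{main}, the K\"ahler forms we obtain depend on
the relatively compact subset. We have glued them only in the presence of a psh
exhaustion, and we do not know whether $X$ itself is always K\"ahlerian.

\end{document}
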